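\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bu}{\mathbf u}
\newcommand{\bq}{\mathbf q}
\newcommand{\bs}{\mathbf s}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
\newcommand{\bff}{\mathbf f}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
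\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fE}{\mathfrak E}
\newcommand{\er}{\mathfrak e}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Acoustic turbulence at low Mach number]{Acoustic turbulence in the low Mach number limit for compressible fluids with stochastic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic Navier--Stokes system in a two- or three-dimensional box with slip walls, driven by a fixed smooth force that is white in time. The viscosity $\nu$ tends to zero and the Mach number is at most a fixed power of $\nu$. For potential forces we prove the zeroth law of turbulence for all dissipative martingale solutions, in the sense of long-time averages: the energy and the dissipation rate converge to finite positive limits that do not depend on the solution. The velocity is asymptotically a superposition of plane Burgers waves. At scales $\nu\ll\ell\ll1$ we determine the structure functions of all orders, obtain the Kadomtsev--Petviashvili spectrum $k^{-2}$, and prove the third-order law predicted by Lindborg. In almost every box, the corresponding results for the gradient part of the velocity hold without assuming that the force is potential.
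\end{abstract}

\subjclass[2020]{60H15, 35R60, 76N10, 76F50, 35Q30}
\keywords{Compressible fluids, stochastic Navier--Stokes equations, low Mach number, anomalous dissipation, acoustic turbulence}
\maketitle

\section{Introduction}

A randomly stirred fluid receives energy at a rate set by the force. The \emph{zeroth law of turbulence} asserts that the fluid dissipates this energy while its velocity stays of order one, however small the viscosity is. For the stochastic Navier--Stokes equations this law, or a weak form of it, usually enters as a hypothesis from which flux laws are deduced, see Bedrossian et al.\ \cite{BCPW}. For compressible fluids, Chen and Glimm \cite{CG} start from a Kolmogorov-type hypothesis in the same spirit. Anomalous dissipation has been constructed for specially designed forces and solutions, see Bru\`e and De Lellis \cite{BDL} and Cheskidov and Peng \cite{CP}. A full statistical theory, covering all solutions driven by a given smooth random force, exists for the Burgers equation. It is due to E, Khanin, Mazel and Sinai \cite{EKMS}, Boritchev \cite{Bor}, and Boritchev and Kuksin \cite{BK}.

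In this paper we obtain such a theory for a \emph{compressible viscous fluid at low Mach number} in dimension $d=2,3$. The density $\vr$ and the velocity $\bu$ solve
\begin{subequations}\label{eq:NS}
\begin{align}
\dd\vr+\dv(\vr\bu)\,\dd t&=0,\label{eq:mass}\\
\dd(\vr\bu)+\Big[\dv(\vr\bu\otimes\bu)-\nu\Delta\bu-\beta\nu\nabla\dv\bu+\frac1{\ep^2}\nabla P(\vr)\Big]\dd t&=\vr\sum_{j\ge1}\bff_j\,\dd W_j\label{eq:mom}
\end{align}
\end{subequations}
in a box with complete slip walls. Here $P(\vr)=(\vr^\gamma-1)/\gamma$ with $\gamma>d/2$, the Mach number is $\ep$, and the Reynolds number is of order $1/\nu$. The ratio $\beta$ and the smooth fields $\bff_j$ are fixed, and the $W_j$ are independent Wiener processes.

The limit $\ep\to0$ on the torus was studied by Breit, Feireisl and Hofmanov\'a \cite{BFH}, following Lions and Masmoudi \cite{LM}. For fixed $\nu$ and on bounded time intervals, they proved that the velocity converges weakly, in law, to a solution of the stochastic incompressible Navier--Stokes system. That limit sees only the solenoidal part of the force. The gradient part feeds acoustic waves. In the whole space these disperse, see Mensah \cite{Men}, but in a container they cannot escape and vanish only in the weak sense. If the force is potential, the limit system of \cite{BFH} is unforced, although the fluid gains energy at a constant rate. Stationary solutions for fixed $\ep$ and $\nu$ were constructed by Breit et al.\ \cite{BFHM}. Chen, Coti Zelati and Yeung \cite{CCY} followed invariant measures through the low Mach number limit in one dimension, with a noise that vanishes in the limit and a linear limit system.

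What becomes of this energy for large times and small viscosity is the problem of \emph{acoustic turbulence}. Zakharov and Sagdeev \cite{ZS} proposed a weakly turbulent spectrum $k^{-3/2}$. Kadomtsev and Petviashvili \cite{KP} argued that shocks form and give the spectrum $k^{-2}$; see \cite{KK} for recent simulations of both regimes. Assuming a field of weak shocks, Lindborg \cite{Lin} derived an analogue of Kolmogorov's four-fifths law. We prove the shock picture for \eqref{eq:NS} when $\nu\to0$ and $\ep\le\nu^N$, with $N$ fixed. For a potential force, the mean dissipation rate tends to the injection rate $\fB$, and the mean energy tends to a finite positive constant. In three dimensions the longitudinal velocity increments over distances $\nu\ll\ell\ll1$ obey
\[
\av{|\delta_\ell u|^p}\asymp\ell^{\min(p,1)},\qquad \av{(\delta_\ell u)^3}\sim-\frac{12}{5(\gamma+1)}\,\fB\,\ell .
\]
The second formula is Lindborg's. No uniqueness, regularity, isotropy or scaling hypothesis is made on the solutions, and the force may excite any set of wave numbers. In almost every box we also allow a solenoidal component in the force, and obtain these laws for the gradient part of $\bu$. We know of no earlier unconditional proof of these laws for the compressible Navier--Stokes system in more than one dimension.

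The proof has to overcome three difficulties:
\begin{itemize}
\item the energy bounds must be uniform in time and in $\ep$, and polynomial in $1/\nu$;
\item the acoustic nonlinearity is quadratic in $(\vr-1)/\ep$, and no derivative of the density of a weak solution is controlled;
\item a stability estimate based on Gronwall's lemma would lose a factor exponential in $1/\nu$.
\end{itemize}
For the first we combine the energy with a pressure estimate in one Lyapunov function. This is a quantitative form of an idea in \cite{BFHM}. For the second we localize the pressure estimate to high frequencies and average it in time. For the third we split the acoustic field into plane waves and compare each of them with an exact solution of the Burgers equation in $L^1$, where the Burgers flow is a contraction.

The averaging of fast waves goes back to Schochet \cite{Sch}. The resonant acoustic system on the torus, with its Burgers structure along lattice directions, appears in the deterministic work of Masmoudi \cite{Mas} and Danchin \cite{Dan}, at fixed viscosity. Resonant averaging of stationary measures was developed for Schr\"odinger equations by Kuksin and Maiocchi \cite{KM}. We also use the commutator identity of Constantin, E and Titi \cite{CET}. The passage from a one-sided gradient bound to the structure functions and the spectrum follows the scheme of \cite{Bor,BK}.

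Section \ref{sec:frame} contains the setting and the main results, Theorems \ref{thm:zero}--\ref{thm:burgers}. The description by Burgers waves is proved in Section \ref{sec:burgers}, and the laws of turbulence are deduced in Section \ref{sec:laws}. The facts that we need about the Burgers equation are proved in the Appendix.

\section{Mathematical framework and the main results}\label{sec:frame}

Let $d\in\{2,3\}$, $\gamma>d/2$ and $\beta\ge1-2/d$. The fluid occupies the box $\prod_{i=1}^d(0,L_i)$. As in \cite{BFHM}, we impose the complete slip condition by reflection. Thus we work on $\T=\prod_i\mathbb R/2L_i\mathbb Z$ with functions satisfying
\begin{equation}\label{eq:sym}
\vr(\iota x)=\vr(x),\qquad\bu(\iota x)=\iota\bu(x)\qquad\text{for all }\iota=\operatorname{diag}(\pm1,\dots,\pm1).
\end{equation}
Vector fields in this class are odd and have zero mean. Integrals over tori, circles and spheres refer to the normalized measure, and $\|\cdot\|_p$ is the corresponding $L^p$ norm. We write $\cP$ and $\cQ$ for the projections onto solenoidal and gradient fields.

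Let $\Gamma=\prod_i(\pi/L_i)\mathbb Z$ and $\hat g_k=\int g\,\ee^{-ik\cdot x}$ for $k\in\Gamma$. Put $k^\circ=k/|k|$, and let $\Gamma_*$ be the set of primitive vectors of $\Gamma$. Every $k\ne0$ is uniquely of the form $ne$ with $n\ge1$ and $e\in\Gamma_*$.

The fields $\bff_j$ belong to the class \eqref{eq:sym}, and $\sum_j\|\bff_j\|_{C^n}^2<\infty$ for every $n$. The total and the acoustic injection rates are
\[
\fB=\frac12\sum_j\|\bff_j\|_2^2,\qquad\fB_\cQ=\frac12\sum_j\|\cQ\bff_j\|_2^2 .
\]
We always assume $\fB_\cQ>0$. The main results require one of two conditions.
\begin{itemize}
\item[(P)] The force is potential: $\cP\bff_j=0$ for all $j$. The box is arbitrary.
\item[(G)] The box is generic: there are $c_0,\tau_0>0$ such that $\big||k|-|l|\big|\ge c_0(|k|+|l|)^{-\tau_0}$ whenever $k,l\in\Gamma$ are not related by a reflection $\iota$. The force is arbitrary.
\end{itemize}
For $k,l$ as in (G), $|k|^2-|l|^2$ is a nontrivial integer combination of the numbers $\pi^2L_i^{-2}$. Since almost every vector is Diophantine, (G) holds for almost every $(L_1,\dots,L_d)$.

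\subsection{The concept of solution and the main results}

Put $\bq=\vr\bu$ and
\begin{gather*}
H(\vr)=\frac{\vr^\gamma-1-\gamma(\vr-1)}{\gamma(\gamma-1)},\qquad
\cE=\int\Big(\frac12\vr|\bu|^2+\frac{H(\vr)}{\ep^2}\Big),\\
\cD=\nu\|\nabla\bu\|_2^2+\beta\nu\|\dv\bu\|_2^2=\nu\|\nabla\cP\bu\|_2^2+(1+\beta)\nu\|\dv\bu\|_2^2 .
\end{gather*}

\begin{definition}\label{def:sol}
A \emph{dissipative martingale solution} of \eqref{eq:NS} consists of a stochastic basis with a complete right-continuous filtration, independent Wiener processes $W_j$ on it, and progressively measurable $\vr,\bu$ in the class \eqref{eq:sym} such that almost surely:
\begin{enumerate}
\item $\vr\ge0$, $\int\vr=1$, $\vr\in C_w([0,\infty);L^\gamma)$, $\bq\in C_w([0,\infty);L^{2\gamma/(\gamma+1)})$ and $\bu\in L^2_{\rm loc}([0,\infty);W^{1,2})$;
\item \eqref{eq:NS} holds when tested with smooth functions of $x$, and so does
\[
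\partial_tb(\vr)+\dv(b(\vr)\bu)+(\vr b'(\vr)-b(\vr))\dv\bu=0
\]
for every $b\in C^1[0,\infty)$ that is constant for large arguments;
\item in the sense of distributions on $(0,\infty)$,
\begin{equation}\label{eq:energy}
\dd\cE+\cD\,\dd t\le I\,\dd t+\sum_j\Big(\int\bq\cdot\bff_j\Big)\dd W_j,\qquad I=\frac12\sum_j\int\vr|\bff_j|^2 .
\end{equation}
\end{enumerate}
The solution is \emph{admissible} if it is stationary, meaning that the law of $(\vr,\bu)$ is invariant under time shifts, or if $\operatorname{ess\,sup}_{0<t<2}\cE(t)$ has finite moments of all orders.
\end{definition}

This is the usual solution class, see \cite{book}. The following existence result is \cite[Theorem 2.11 and Remark 2.6]{BFHM}, specialized to our force.

\begin{theorem}
Let $d=3$ and $L_1=L_2=L_3=1$. For all $\ep,\nu>0$, system \eqref{eq:NS} has a stationary dissipative martingale solution.
\end{theorem}

The extension to $d=2$ is noted in \cite{BFHM}, and the side lengths play no role in the construction. We do not repeat it, since our results are statements about an arbitrary admissible solution.

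Fix a free ultrafilter on $\mathbb N$. The \emph{long-time average} of a process $X$ is the limit along this ultrafilter
\[
\av X=\lim_n\frac1n\int_1^n\E X(t)\,\dd t .
\]
For a stationary process it is the expectation. None of our constants depends on the ultrafilter, so all bounds hold for the lower and upper limits as well.

The limit statistics are built from one Burgers equation for each direction $e\in\Gamma_*$. On the circle of length $2\pi/|e|$ consider
\begin{equation}\label{eq:limit}
\dd v+\frac{\gamma+1}4\,\partial_y(v^2)\,\dd t=\dd Z_e,\qquad Z_e(t,y)=2\operatorname{Re}\sum_{n\ge1}\varsigma_{e,n}\mathcal W_n(t)\,\ee^{in|e|y}.
\end{equation}
Here $\varsigma_{e,n}^2=\frac14\sum_j|e^\circ\cdot\widehat{(\bff_j)}_{ne}|^2$, and the $\mathcal W_n$ are independent complex Wiener processes with $\E|\mathcal W_n(t)|^2=t$. The law at time $t$ of the vanishing viscosity solution with $v(0)=0$ converges, as $t\to\infty$, to a measure $\mu_e$ on $L^1$; see Lemma \ref{lem:mu}. This is the stationary measure studied in \cite{EKMS,BK}. Put
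\[
\fE=\sum_{e\in\Gamma_*}\int\|v\|_2^2\,\mu_e(\dd v).
\]

\begin{theorem}[Zeroth law]\label{thm:zero}
Assume {\rm(P)} or {\rm(G)}. There is $N<\infty$ such that the following holds along every sequence of admissible solutions with $\nu\to0$ and $\ep\le\nu^N$. We have $0<\fE<\infty$ and
\[
\av{\|\cQ\bu\|_2^2}\to\fE,\qquad\Av{\int\frac{H(\vr)}{\ep^2}}\to\frac\fE2,\qquad\liminf\,(1+\beta)\nu\av{\|\dv\bu\|_2^2}\ge\fB_\cQ .
\]
Under {\rm(P)}, moreover,
\[
\av\cE\to\fE,\qquad\av\cD\to\fB,\qquad\av{\|\nabla\cP\bu\|_2^2}\to0 .
\]
\end{theorem}

Let $\Delta_hg=g(\cdot+h)-g$. The absolute and the signed longitudinal structure functions of a vector field $\bw$ on $\T$ are
\[
S_p(\ell;\bw)=\Av{\int_{\mathbb S^{d-1}}\!\int_\T|\Delta_{\ell\omega}\bw\cdot\omega|^p\,\dd x\,\dd\omega},\qquad
S^\parallel_3(\ell;\bw)=\Av{\int_{\mathbb S^{d-1}}\!\int_\T(\Delta_{\ell\omega}\bw\cdot\omega)^3\,\dd x\,\dd\omega}.
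\]
For a weak solution, $S_p(\ell;\bu)$ is not known to be finite when $p>2$. We therefore also use the field
\[
\bu^\flat=\ee^{\nu^4\Delta}\cQ(\vr\bu),
\]
which is smoothed at the length $\nu^2$, far below the viscous length $\nu$.

\begin{theorem}[Inertial range]\label{thm:inertial}
Assume {\rm(P)} or {\rm(G)}, and let $p>0$. There are $N,\nu_0,C,\Lambda>0$ such that, if $\nu\le\nu_0$ and $\ep\le\nu^N$, every admissible solution has the following properties for $C\nu\le\ell\le1/C$.
\begin{enumerate}
\item $C^{-1}\ell^{\min(p,1)}\le S_p(\ell;\bu^\flat)\le C\ell^{\min(p,1)}$. If $p\le2$, the same holds for $S_p(\ell;\cQ\bu)$.
\item $\displaystyle\Big|S_3^\parallel(\ell;\bu^\flat)+\frac{36}{(\gamma+1)d(d+2)}\,\fB_\cQ\,\ell\Big|\le C\big((\nu\ell)^{1/2}+\ell^3\big)$.
\item $\displaystyle C^{-1}\ell\le\Av{\sum_{1/(\Lambda\ell)\le|k|\le\Lambda/\ell}|\widehat{(\cQ\bu)}_k|^2}\le C\ell$.
\end{enumerate}
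Under {\rm(P)}, the projection $\cQ$ may be omitted in these statements and in the definition of $\bu^\flat$.
\end{theorem}

Part (c) says that the energy spectrum, averaged over a layer around the wave number $k=1/\ell$, is comparable to $k^{-2}$. Both theorems rest on the following description of the flow.

\begin{theorem}[Plane Burgers waves]\label{thm:burgers}
Assume {\rm(P)} or {\rm(G)}. There are $N,\nu_0,C,c>0$ with the following property. If $\nu\le\nu_0$ and $\ep\le\nu^N$, then for every admissible solution there are random profiles $v_e(t,y)$, $e\in\Gamma_*$, which are smooth, $2\pi/|e|$-periodic and of zero mean in $y$, and vanish for all but finitely many $e$, such that
\begin{gather}
\av{\|\cQ\bu-\bU\|_2^2}\le C\ep^c,\qquad\bU(t,x)=\sum_ee^\circ\,v_e(t,e^\circ\cdot x),\label{eq:approx}\\
\Big(\E\big[\max_y\partial_yv_e(t,y)\big]^n\Big)^{1/n}\le C_n(1+|e|)^{-d-1}\qquad\text{for all }t,n\ge1 .\label{eq:onesided}
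\end{gather}
The constants $C_n$ do not depend on $\ep$, $\nu$ or the solution. Along any sequence of such solutions with $\nu\to0$, we have $\av{F(v_e)}\to\int F\,\dd\mu_e$ for every $e$ and every bounded Lipschitz function $F$ on $L^1$.
\end{theorem}

\begin{remark}
The exponent $N$ can be computed from the proof, but it is large and we do not optimize it. The results say nothing about the inviscid limit at a fixed Mach number, or about the zeroth law for the solenoidal flow. If neither (P) nor (G) holds, that flow may scatter acoustic energy between directions, and of the conclusions above we prove only the lower bound on the dissipation (Proposition \ref{prop:diss}).
\end{remark}

\section{Proof of Theorem \ref{thm:burgers}}\label{sec:burgers}

Fix an admissible solution and put
\[
Y=1+\cE,\qquad D=\|\nabla\bu\|_2^2,\qquad\varphi=\frac{\vr-1}\ep,\qquad\alpha=\frac{\gamma+1}2,\qquad\kappa=\frac{(1+\beta)\nu}2 .
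\]
Implicit constants depend only on $d,\gamma,\beta$, the box, the force, and the order of the moment under consideration.

We use three auxiliary parameters: a bound $R$ on the directions $e$, a smoothing length $\delta$, and a Fourier cut-off $K$. They satisfy
\begin{equation}\label{eq:param}
1\le\nu^{-1}\le R\le\delta^{-1}\le K/4,\qquad\ep K^{C_0}\le1,
\end{equation}
with $C_0$ sufficiently large. Errors are of three kinds:
\[
\er_1=K^C\ep^c,\qquad\er_2=\delta^{-C}K^{-c}+\er_1,\qquad\er_3=R^C\delta^c+\er_2 .
\]
The exponents $C,c>0$ may change from line to line but never depend on the parameters. Thus a positive power of an error is an error of the same kind. Also, $\er_1,\er_2,\er_3$ absorb powers of $K$, $1/\delta$, $R$ respectively, and all three absorb powers of $1/\nu$.

Only finitely many estimates are involved. At the end we can therefore take $K=\ep^{-c_1}$, $\delta=K^{-c_2}$ and $R=\delta^{-c_3}$ with sufficiently small $c_i>0$. We then take $N$ so large that $\ep\le\nu^N$ and $\nu\le\nu_0$ imply \eqref{eq:param} and
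\begin{equation}\label{eq:choice}
\er_1+\er_2+\er_3+\nu^{-C}R^{-c}\lesssim\ep^{c'}
\end{equation}
for some $c'>0$. In particular, we may assume that all errors are at most one.

\subsection{Uniform bounds}

By \eqref{eq:energy}, $\cE$ is a continuous semimartingale plus a distribution with nonpositive derivative. It therefore has an adapted c\`adl\`ag version on $(0,\infty)$, which we use from now on. By weak lower semicontinuity, this version dominates the energy of $(\vr(t),\bq(t))$ at every time. An inequality between differentials will mean that the difference is monotone. Such inequalities are preserved by It\^o's formula for increasing functions.

We have $P(\vr)=\vr-1+(\gamma-1)H(\vr)$. Moreover, $H\asymp(\vr-1)^2$ for $\vr\le2$ and $H\asymp\vr^\gamma$ for $\vr\ge2$. Hence
\begin{equation}\label{eq:elem}
\begin{gathered}
\|\vr-1\|_\gamma\lesssim(\ep^2Y)^{1/2}+(\ep^2Y)^{1/\gamma},\qquad\|\vr\|_\gamma\lesssim\Theta:=1+(\ep^2Y)^{1/\gamma},\\
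\|\varphi\|_1+\|\bq\|_1^2\lesssim Y .
\end{gathered}
\end{equation}
Since $\gamma>d/2$, we can fix exponents $1<r<2<s$ and $m>2$ with
\[
\frac1\gamma+\frac2s+\frac1m=1,\qquad W^{1,r}(\T)\subset L^s(\T).
\]
Then $\|\bu\|_s^2\lesssim D$.

Fix a concave nondecreasing $b\in C^1[0,\infty)$ that equals $\vr-1$ for $\vr\le2$ and is constant for $\vr\ge3$. The function $b_1=\vr b'-b$ is bounded and equals $1$ for $\vr\le2$. Also,
\begin{equation}\label{eq:b}
b\le\vr-1,\qquad b^2\lesssim H\lesssim Pb .
\end{equation}
Let $\Pi_L$ be the projection onto the Fourier modes $|k|\le L$, and put $\cT_L=\nabla\Delta^{-1}(\mathrm{Id}-\Pi_L)$.

\begin{lemma}\label{lem:bog}
Let $L\ge0$, $b=b(\vr)$, $\psi=\cT_Lb$ and $J_L=\int\bq\cdot\psi$. Then
\begin{equation}\label{eq:bog}
\dd J_L=\Big[\frac1{\ep^2}\int P(\vr)(\mathrm{Id}-\Pi_L)b-\int\bq\cdot\cT_L(b_1\dv\bu)+G_L\Big]\dd t+\sum_j\Big(\int\vr\bff_j\cdot\psi\Big)\dd W_j,
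\end{equation}
where $|G_L|\lesssim(1+L)^d\big(\Theta D+D^{1/2}\big)\|b\|_m$. Moreover, for any $g\in L^r$,
\begin{equation}\label{eq:bog2}
\|\psi\|_\infty\lesssim(1+L)^d,\qquad\Big|\int\bq\cdot\cT_Lg\Big|\lesssim(1+L)^d\,\Theta D^{1/2}\|g\|_r .
\end{equation}
\end{lemma}

\begin{proof}
The projection $\Pi_L$ has norm $O((1+L)^d)$ on every Lebesgue space. The Sobolev, H\"older and Calder\'on--Zygmund inequalities give \eqref{eq:bog2}, as well as the stated bound for
\[
G_L=\int\vr\bu\otimes\bu:\nabla\psi-\int\bq\cdot\cT_L\dv(b\bu)-2\kappa\int\dv\bu\,\dv\psi .
\]
The renormalized equation gives $\partial_t\psi=-\cT_L\dv(b\bu)-\cT_L(b_1\dv\bu)\in L^2_{\rm loc}(L^s)$. Replace $\psi$ by its Fej\'er means in $x$ and apply the product rule to the finitely many Fourier coefficients. We can pass to the limit. Indeed, $\bq\in L^2_{\rm loc}(L^{s'})$, the means converge in $W^{1,p}$ for every $p<\infty$, and their divergences are bounded and converge weakly-$*$ in $L^\infty$.
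\end{proof}

\begin{proposition}\label{prop:moments}
If $\ep^2\le\nu\le1$, then for every integer $n\ge1$
\begin{equation}\label{eq:moments}
\av{Y^{n-1}(Y+D)}\le C_n\nu^{-n},\qquad\E Y(t)^n=o(t)\quad\text{as }t\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:b} and $\int\vr=1$ we have $\int b\le0$, while $\int P=(\gamma-1)\int H\ge0$. So $\int P\,(\mathrm{Id}-\Pi_0)b\gtrsim\int H$. Since $\int\vr|\bu|^2\lesssim\Theta D$, Lemma \ref{lem:bog} gives
\[
\dd J_0\ge\big[cY-C\Theta(1+D)\big]\dd t+\dd\mathcal M_1,\qquad\dd[\mathcal M_1]\lesssim\dd t,\qquad|J_0|\lesssim Y^{1/2}.
\]
Here and below the $\mathcal M_i$ are continuous local martingales.

Let $\Psi(z)=\int_0^z(1+(\ep^2z')^{1/\gamma})\,\dd z'$. Then $\Psi'(Y)=\Theta$, $\Psi''(Y)\le\Theta/Y$ and $\Psi(Y)\asymp\Theta Y$. As $I\lesssim1$, the energy inequality yields
\[
\dd\Psi(Y)\le\Theta(C-\nu D)\,\dd t+\dd\mathcal M_2,\qquad\dd[\mathcal M_2]\lesssim\Theta^2Y\,\dd t .
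\]
For a small fixed $c_*>0$, the process $\cL=\Psi(Y)-c_*\nu J_0$ thus satisfies $\cL\asymp\Theta Y$ and
\[
\dd\cL\le\big[C\Theta-c\nu(Y+D)\big]\dd t+\dd\mathcal M_3,\qquad\dd[\mathcal M_3]\lesssim\Theta\cL\,\dd t .
\]
Hence the drift of $\cL^n$ is at most $n\cL^{n-1}[C_n\Theta-c\nu(Y+D)]$. We have $\Theta\le1+(\nu Y)^{1/\gamma}$. So the negative term dominates when $\nu Y$ exceeds a constant depending on $n$, and otherwise $\Theta\lesssim1$ and $\cL\lesssim1/\nu$. It follows that
\[
\dd\cL^n+c_n\nu Y^{n-1}(Y+D)\,\dd t\le C_n\nu^{1-n}\dd t+\dd\mathcal M_4 .
\]
If $Y(1)$ has all moments, localization and Fatou's lemma give
\[
\E\cL(t)^n+c_n\nu\,\E\int_1^tY^{n-1}(Y+D)\le\E\cL(1)^n+C_n\nu^{1-n}t .
\]
This proves the first claim. Used with $2n$ in place of $n$, it gives $\E Y(t)^n=O(t^{1/2})$.

For a stationary solution, apply the same argument on the event $\{Y(1)\le L\}$. By stationarity, $\E\min(Y(1)^n,L')\le C_n\nu^{-n}+L'\,\mathbb P(Y(1)>L)$. Letting $L\to\infty$ and then $L'\to\infty$ shows that $Y(1)$ has all moments.
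\end{proof}

Two consequences will be used repeatedly.

First, \emph{drifts have zero average}. Suppose that $\dd X=G\,\dd t+\sum_jg_j\,\dd W_j$, where $|X|+\sum_j|g_j|^2\le C'Y^n$ and $|G|\le C'Y^n(1+D)$ for some deterministic $C'$ and $n$. Then $\av G=0$. In the same way, \eqref{eq:energy} and \eqref{eq:elem} give
\begin{equation}\label{eq:upper}
\av\cD\le\av I\le\fB+C\ep/\nu .
\end{equation}

Second, call a process \emph{negligible} if it is bounded by a multiple of $K^C\ep^cY^C(1+D)$. A negligible process has average $O(\er_1)$.

\subsection{Compactness}

Write $g^K=\Pi_Kg$. Splitting $\T$ into $\{\vr\le2\}$ and $\{\vr>2\}$, we see that $\varphi$ and $\bq$ are each the sum of a part of size $O(Y^{1/2})$ in $L^2$ and a part of size $O(\ep Y)$ in $L^1$. Therefore
\begin{equation}\label{eq:low}
\|\varphi^K\|_2+\|\bq^K\|_2\lesssim Y,\qquad\|\bq^K-\bu^K\|_\infty\lesssim K^d\|\vr-1\|_\gamma D^{1/2}.
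\end{equation}
The next estimate replaces the missing regularity of the density.

\begin{proposition}\label{prop:closure}
Let $X=\|\vr\bu\otimes\bu-\bq^K\otimes\bq^K\|_1+\|\ep^{-2}H(\vr)-\frac12(\varphi^K)^2\|_1$. Then $\av{YX}\lesssim\er_2$.
\end{proposition}

\begin{proof}
Since $X\lesssim Y^2$, we have $\av{YX}^2\lesssim\av X\av{Y^4}$. It is enough to estimate $\av X$.

The norms $\|(\vr-1)\bu\otimes\bu\|_1$ and $\|\bu^K\otimes\bu^K-\bq^K\otimes\bq^K\|_1$ are negligible, and $\|\bu\otimes\bu-\bu^K\otimes\bu^K\|_1\lesssim D/K$. This settles the first term of $X$.

For the second term we average \eqref{eq:bog} with $L=K$. The term $G_K$ is negligible because $\|b\|_m^m\lesssim\ep^2Y$. The function $b_1-1$ is supported in $\{\vr>2\}$, a set of measure $O(\ep^2Y)$. Since $r<2$, \eqref{eq:bog2} shows that replacing $b_1$ by $1$ causes a negligible error. Finally,
\[
\int\bq\cdot\cT_K\dv\bu=\|(\mathrm{Id}-\Pi_K)\cQ\bu\|_2^2+\int(\vr-1)\bu\cdot(\mathrm{Id}-\Pi_K)\cQ\bu,
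\]
and the last integral is negligible. Thus
\begin{equation}\label{eq:highp}
\Av{\ep^{-2}\int P(\vr)(\mathrm{Id}-\Pi_K)b}\lesssim K^{-2}\nu^{-1}+\er_1 .
\end{equation}

Let $\cG=\{x:|\vr-1|\le\ep^{1/2}\}$ and $\varphi_\cG=\varphi\mathbf 1_\cG$, so that $\|\varphi_\cG\|_2^2\lesssim Y$. Outside $\cG$ we have $|\vr-1|+|P|+|b|\lesssim\ep^{-1/2}H$. Hence each of $\varphi$, $P/\ep$ and $b/\ep$ differs from $\varphi_\cG$ by $O(\ep^{1/2}Y)$ in $L^1$. It follows that $\ep^{-2}\int P\,\Pi_Kb-\|\Pi_K\varphi_\cG\|_2^2$ is negligible. By Taylor's formula on $\cG$ and \eqref{eq:b} outside $\cG$,
\[
\ep^{-2}\int Pb\ge\|\varphi_\cG\|_2^2-C\ep^{1/2}Y+c\,\ep^{-2}\int_{\cG^c}H .
\]
So \eqref{eq:highp} implies
\begin{equation}\label{eq:highphi}
\Av{\|(\mathrm{Id}-\Pi_K)\varphi_\cG\|_2^2+\ep^{-2}\int_{\cG^c}H}\lesssim K^{-2}\nu^{-1}+\er_1 .
\end{equation}
Up to negligible terms, the second term of $X$ is bounded by
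\[
\ep^{-2}\int_{\cG^c}H+CY^{1/2}\|(\mathrm{Id}-\Pi_K)\varphi_\cG\|_2 .
\]
The claim follows from \eqref{eq:highphi} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Acoustic equation}

For $e\in\Gamma_*$ and $n\in\mathbb Z\setminus\{0\}$ define
\[
w_{e,n}=\tfrac12\big(\hat\varphi_{ne}+e^\circ\cdot\hat\bq_{ne}\big),\qquad w_e^K(y)=\sum_{0<|ne|\le K}w_{e,n}\,\ee^{in|e|y}.
\]
The profiles $w_e^K$ are real. With $\bs=\cP\bq^K$ we have
\begin{equation}\label{eq:planes}
\varphi^K=\sum_ew_e^K(e^\circ\cdot x),\qquad\bq^K=\bs+\sum_ee^\circ w_e^K(e^\circ\cdot x).
\end{equation}
For $k=ne$ with $n\ge1$ we also write $a_k=w_{e,n}$. Then $\hat\varphi_k=a_k+\overline{a_{-k}}$ and $k^\circ\cdot\hat\bq_k=a_k-\overline{a_{-k}}$. System \eqref{eq:NS} gives
\begin{equation}\label{eq:ak}
\dd a_k+\frac{i|k|}\ep a_k\,\dd t=-\Big[\frac{i|k|}2\,k^\circ\cdot\hat{\mathbb F}_kk^\circ+\kappa|k|^2k^\circ\cdot\hat\bu_k\Big]\dd t+\frac12\sum_jk^\circ\cdot\widehat{(\vr\bff_j)}_k\,\dd W_j,
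\end{equation}
where $\mathbb F=\vr\bu\otimes\bu+(\gamma-1)\ep^{-2}H(\vr)\,\mathrm{Id}$.

The \emph{elementary variables} are the $w_{e,n}$ with $|ne|\le K$, to which we assign the frequency $n|e|$, and the components of the $\hat\bs_k$, to which we assign the frequency $0$. The frequency of a monomial in these variables is the sum of the frequencies of its factors.

\begin{lemma}\label{lem:nonres}
Let $\zeta$ be a monomial of degree at most $4$ and frequency $\Omega$. If $|\Omega|\ge\ep^{1/2}$, then $|\av\zeta|\lesssim\er_1$. If $|\Omega-\Omega_0|\ge\ep^{1/2}$ and $1\le t_1\le t_2$, then
\[
\E\Big|\int_{t_1}^{t_2}\ee^{i\Omega_0t/\ep}\zeta\,\dd t\Big|^2\lesssim\ep K^4\,\E\Big[Y(t_1)^8+Y(t_2)^8+(1+t_2-t_1)\int_{t_1}^{t_2}Y^8(1+D)\,\dd t\Big].
\]
\end{lemma}

\begin{proof}
An elementary variable $\xi$ of frequency $\Omega_\xi$ satisfies $\dd\xi+i\Omega_\xi\ep^{-1}\xi\,\dd t=G\,\dd t+\sum_jg_j\,\dd W_j$ with
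\[
|\xi|\lesssim Y,\qquad|G|\lesssim K^2(Y+D^{1/2}),\qquad\sum_j|g_j|^2\lesssim1 .
\]
By It\^o's formula, $\zeta$ satisfies an equation of the same form with $|\zeta|\lesssim Y^4$, $|G|\lesssim K^2Y^3(Y+D^{1/2})$ and $\sum_j|g_j|^2\lesssim Y^6$. Averaging gives $\av\zeta=\ep\av G/(i\Omega)$. For the second claim, integrate the identity
\[
\ee^{i\Omega_0t/\ep}\zeta\,\dd t=\frac{i\ep}{\Omega-\Omega_0}\Big[\dd\big(\ee^{i\Omega_0t/\ep}\zeta\big)-\ee^{i\Omega_0t/\ep}\Big(G\,\dd t+\sum_jg_j\,\dd W_j\Big)\Big].\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:triad}
Let $e_i\in\Gamma_*$ and $n_i\in\mathbb Z$ satisfy $0<|n_ie_i|\le K$ for $i=1,2,3$, and let $\sum_in_ie_i=0$. Unless $e_1=e_2=e_3$, we have $\big|\sum_in_i|e_i|\big|\gtrsim K^{-3}$. In particular, this quantity is at least $\ep^{1/2}$.
\end{lemma}

\begin{proof}
If the vectors are not collinear, they are the sides of a lattice triangle, whose area is bounded below. By Heron's formula, $16$ times the squared area is the product of the four numbers $\big||n_1e_1|\pm|n_2e_2|\pm|n_3e_3|\big|$. Each is at most $3K$, so each is $\gtrsim K^{-3}$. If the vectors are collinear, we may assume $e_1=e_2=-e_3$. Then $n_3=n_1+n_2$ and the sum equals $2n_3|e_3|$.
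\end{proof}

The monomial $a_ka_{-k}$ has frequency $2|k|$. Lemma \ref{lem:nonres} therefore gives equipartition:
\begin{equation}\label{eq:equi}
\av{\|\cQ\bq^K\|_2^2}=\sum_e\av{\|w_e^K\|_2^2}+O(\er_1)=\av{\|\varphi^K\|_2^2}+O(\er_1).
\end{equation}
It also gives a gradient bound for the profiles. Put
\[
\Xi=\sum_e\|\partial_yw_e^K\|_2^2,\qquad\Upsilon=1+\sum_e\|w_e^K\|_2^2\lesssim Y^2 .
\]
The difference $\Xi-\|\dv\bq^K\|_2^2$ is a combination of the monomials $a_ka_{-k}$ and their conjugates, and all monomials in $\Upsilon$ have frequency zero. By Lemma \ref{lem:nonres}, \eqref{eq:low} and \eqref{eq:moments},
\begin{equation}\label{eq:Xi}
\av\Xi\le\av{\|\dv\bu\|_2^2}+C\er_1\lesssim\nu^{-1},\qquad\av{\Upsilon\,\Xi}\lesssim\nu^{-3}.
\end{equation}

Now let $k=ne$ with $n\ge1$ and $|k|\le1/\delta$. In \eqref{eq:ak} we replace $\hat\bu_k$ by $\hat\bq_k$, and $\mathbb F$ by $\bq^K\otimes\bq^K+\frac{\gamma-1}2(\varphi^K)^2\mathrm{Id}$. By Proposition \ref{prop:closure} and \eqref{eq:low}, the error $\mathsf r_k$ satisfies $\av{Y|\mathsf r_k|}\lesssim\er_2$.

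Next we insert \eqref{eq:planes} and keep the monomials whose frequency is within $\ep^{1/2}$ of $|k|$. By Lemma \ref{lem:triad}, the only such products of two acoustic variables come from $(w_e^K)^2$. Their coefficient in $e^\circ\cdot\mathbb Fe^\circ$ is $1+\frac{\gamma-1}2=\alpha$. Products of two components of $\bs$ have frequency $0$, and $\overline{a_{-k}}$ has frequency $-|k|$. The mixed products that remain are $\mathsf M_{kl}a_l$, where $0<|l|\le K$ and
\begin{equation}\label{eq:M}
\mathsf M_{kl}=-i\,(k\cdot\hat\bs_{k-l})(k^\circ\cdot l^\circ)\,\mathbf 1_{\{||k|-|l||<\ep^{1/2}\}} .
\end{equation}
Thus the drift on the right of \eqref{eq:ak} equals
\begin{equation}\label{eq:drift}
-\frac{i\alpha|k|}2\big[(w_e^K)^2\big]_n-\kappa|k|^2a_k+\sum_l\mathsf M_{kl}a_l+\mathsf N_k+\mathsf r_k .
\end{equation}
Here $[\,\cdot\,]_n$ is the coefficient of $\ee^{in|e|y}$. The term $\mathsf N_k$ is a sum of $O(K^C)$ monomials of degree at most $2$, with coefficients $O(K^2)$, whose frequencies differ from $|k|$ by at least $\ep^{1/2}$.

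Since $\bs$ is real and odd, $\hat\bs_k$ is purely imaginary. Since $\dv\bs=0$, we have $k\cdot\hat\bs_{k-l}=l\cdot\hat\bs_{k-l}$. Consequently $\mathsf M$ is \emph{real and antisymmetric}.

Fix an even Schwartz function $\eta\ge0$ on $\mathbb R$ with integral one whose Fourier transform $\hat\eta$ is supported in $[-1,1]$. Put $\eta_\delta=\delta^{-1}\eta(\cdot/\delta)$ and $w_e^\delta=\eta_\delta*w_e^K$. The commutator
\[
\mathsf C_e=\eta_\delta*(w_e^K)^2-(w_e^\delta)^2=\frac12\iint\eta_\delta(h)\eta_\delta(h')\big(w_e^K(\cdot-h)-w_e^K(\cdot-h')\big)^2\,\dd h\,\dd h'
\]
satisfies
\begin{equation}\label{eq:comm}
\|\mathsf C_e\|_1+\delta\|\partial_y\mathsf C_e\|_1\lesssim\delta^2\|\partial_yw_e^K\|_2^2 .
\end{equation}
Multiply \eqref{eq:ak} by $\hat\eta(\delta|k|)\ee^{in|e|y}$, add the complex conjugate, and sum over $n\ge1$. By \eqref{eq:drift} we obtain
\begin{equation}\label{eq:profile}
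\begin{split}
\dd w_e^\delta+\frac1\ep\partial_yw_e^\delta\,\dd t={}&\Big[-\frac\alpha2\partial_y(w_e^\delta)^2+\kappa\partial_y^2w_e^\delta-\frac\alpha2\partial_y\mathsf C_e+\mathsf M^e+\mathsf N^e+\mathsf r^e\Big]\dd t\\
&+\sum_j(\sigma_{e,j}^\delta+\sigma'_{e,j})\,\dd W_j .
\end{split}
\end{equation}
The functions $\mathsf M^e,\mathsf N^e,\mathsf r^e$ come from the last three terms of \eqref{eq:drift}. The deterministic part of the noise coefficient is
\[
\sigma_{e,j}^\delta=\eta_\delta*\sigma_{e,j},\qquad\sigma_{e,j}(y)=\frac12\sum_{n\ne0}e^\circ\cdot\widehat{(\bff_j)}_{ne}\,\ee^{in|e|y},
\]
and $\sigma'_{e,j}$ comes from $(\vr-1)\bff_j$. We have
\begin{equation}\label{eq:rem}
\av{Y\|\mathsf r^e\|_\infty}\lesssim\er_2,\qquad\sum_j\|\sigma'_{e,j}\|_{C^2}^2\lesssim K^C\ep^2Y^2 .
\end{equation}
Finally, put $B_e=\frac12\sum_j\|\sigma_{e,j}\|_2^2$. Each $k\ne0$ lies on the two rays $\pm e$, so $\sum_eB_e=\fB_\cQ/2$. For every $n$, the sums $\sum_j\|\sigma_{e,j}\|_{W^{n,2}}^2$ decay faster than any power of $|e|$.

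\subsection{Energy balance of the acoustic waves}

\begin{proposition}\label{prop:diss}
For any box and any force there are $N,\nu_0,C,c>0$ such that, if $\nu\le\nu_0$ and $\ep\le\nu^N$,
\[
(1+\beta)\nu\av{\|\dv\bu\|_2^2}\ge\fB_\cQ-C\ep^c,\qquad\av\cD\le\fB+C\ep^c .
\]
Under {\rm(P)}, $\av{\|\nabla\cP\bu\|_2^2}\le C\ep^c$.
\end{proposition}

\begin{proof}
Apply It\^o's formula to $\frac12\|w_e^\delta\|_2^2$ and average. The transport term and the Burgers term drop out. The contribution of $\mathsf N^e$ is $O(\er_1)$ by Lemma \ref{lem:nonres}, and $\mathsf r^e$, $\sigma'_{e,j}$ are controlled by \eqref{eq:rem}. Bernstein's inequality gives $\|\partial_yw_e^\delta\|_\infty\lesssim\delta^{-3/2}\|w_e^K\|_2$. With \eqref{eq:comm} and \eqref{eq:Xi} we get
\begin{equation}\label{eq:flux}
\sum_e\av{\|\mathsf C_e\|_1\|\partial_yw_e^\delta\|_\infty}\lesssim\delta^{1/2}\av{\Upsilon\,\Xi}\lesssim\delta^{1/2}\nu^{-3}.
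\end{equation}
Put $g_k=\hat\eta(\delta|k|)^2$. By the antisymmetry of $\mathsf M$,
\[
\sum_e\int w_e^\delta\,\mathsf M^e=2\sum_{k,l}g_k\mathsf M_{kl}\operatorname{Re}(\overline{a_k}a_l)=\sum_{k,l}(g_k-g_l)\mathsf M_{kl}\operatorname{Re}(\overline{a_k}a_l).
\]
This is negligible, since $|g_k-g_l|\lesssim\ep^{1/2}$ whenever $\mathsf M_{kl}\ne0$. Summing over the $O(\delta^{-d})$ directions with $w_e^\delta\ne0$, we find
\[
\kappa\sum_e\av{\|\partial_yw_e^\delta\|_2^2}=\frac12\sum_{e,j}\|\sigma_{e,j}^\delta\|_2^2+O(\er_3)=\frac{\fB_\cQ}2+O(\er_3).
\]
The left side is at most $\kappa\av\Xi$. Now \eqref{eq:Xi} and the choice \eqref{eq:choice} prove the first inequality. The second is \eqref{eq:upper}. Under (P) we have $\fB=\fB_\cQ$, and subtracting the two gives $\nu\av{\|\nabla\cP\bu\|_2^2}\lesssim\ep^c$. Increasing $N$ absorbs the factor $\nu$.
\end{proof}

This proposition does not involve $R,\delta,K$, so we may choose these parameters afresh below. From now on we assume (P) or (G).

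\begin{lemma}\label{lem:scatter}
For every $e$ we have $\av{Y\|\mathsf M^e\|_\infty}\lesssim\er_1$.
\end{lemma}

\begin{proof}
Under (P), Proposition \ref{prop:diss} and \eqref{eq:low} give $\av{\|\bs\|_2^2}\lesssim\er_1$. Since $\|\mathsf M^e\|_\infty\lesssim K^CY\|\bs\|_2$, the claim follows.

Under (G), if $C_0$ in \eqref{eq:param} is large, then $\mathsf M_{kl}=0$ unless $l$ lies in the orbit $\{\iota k\}$ of $k$. By \eqref{eq:sym} we have $a_{\iota k}=a_k$ and $\mathsf M_{\iota k,\iota l}=\mathsf M_{kl}$. Hence $\sum_l\mathsf M_{kl}a_l=a_k\sum_l\mathsf M_{kl}$, and the row sum is the same for all $k$ in the orbit. These row sums add up to zero by antisymmetry. Therefore $\mathsf M^e=0$.
\end{proof}

\subsection{Comparison with the Burgers equation}

Let $|e|\le R$, $1\le T\le(1+R)^{d+1}$ and $t\ge1+T$. On the time interval $[t-T,t]$ we pass to a frame moving with the speed of sound. For $0\le\tau\le T$, a tilde denotes the transformation
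\[
\tilde g(\tau,y)=g\big(t-T+\tau,\;y+(\tau-T)/\ep\big).
\]
Put $\tilde W_j(\tau)=W_j(t-T+\tau)-W_j(t-T)$ and
\begin{equation}\label{eq:Z}
Z(\tau)=\sum_j\int_0^\tau\tilde\sigma_{e,j}^\delta\,\dd\tilde W_j .
\end{equation}
The law of $Z$ does not depend on $t$. Let $v$ solve the viscous Burgers equation \eqref{eq:B} with this $Z$ and with $v(0)=\tilde w_e^\delta(0)$. Define $v_e^T(t)=v(T)$, and put $v_e^T(t)=0$ for $t<1+T$. This is a measurable process, because $v$ depends continuously on its data.

\begin{proposition}\label{prop:compare}
We have $\av{\|w_e^\delta-v_e^T\|_1}\lesssim\er_3$.
\end{proposition}

\begin{proof}
In the moving frame the term $\ep^{-1}\partial_yw_e^\delta$ disappears from \eqref{eq:profile}. We collect the oscillating terms and the small noise in
\[
X(\tau)=\int_0^\tau\tilde{\mathsf N}^e\,\dd\tau'+\sum_j\int_0^\tau\tilde\sigma'_{e,j}\,\dd\tilde W_j .
\]
Apply Lemma \ref{lem:nonres} with $\Omega_0=n|e|$ to the $n$-th Fourier coefficient of the first integral, and use \eqref{eq:rem} for the second. As $T\le K^C$, we get
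\[
\E\|X(\tau)\|_{C^2}^2\lesssim K^C\ep^c\,\E\Big[Y(t-T)^8+Y(t-T+\tau)^8+\int_{t-T}^tY^8(1+D)\Big].
\]
Averaging over $t$ gives
\begin{equation}\label{eq:X}
\Av{\|X(T)\|_{C^2}^2+\int_0^T\|X\|_{C^2}^2\,\dd\tau}\lesssim\er_1 .
\end{equation}
The function $\tilde w_e^\delta-X$ has the same initial value as $v$. It solves \eqref{eq:B} with the same $Z$ and the additional source
\[
h=-\frac\alpha2\partial_y\tilde{\mathsf C}_e+\tilde{\mathsf M}^e+\tilde{\mathsf r}^e-\frac\alpha2\partial_y\big(2\tilde w_e^\delta X-X^2\big)+\kappa\partial_y^2X .
\]
By Lemma \ref{lem:B}(b),
\[
\|w_e^\delta(t)-v_e^T(t)\|_1\le\|X(T)\|_1+\int_0^T\|h\|_1\,\dd\tau .
\]
By \eqref{eq:comm}, \eqref{eq:Xi}, Lemma \ref{lem:scatter} and \eqref{eq:rem}, the first three terms of $h$ contribute at most $CT(\delta\nu^{-1}+\er_2)\lesssim\er_3$ to the average. The remaining terms contribute $O(\er_1)$, by \eqref{eq:X} and $\|w_e^\delta\|_{W^{1,2}}\lesssim KY$.
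\end{proof}

We now define the profiles of Theorem \ref{thm:burgers}. For $|e|\le R$ put $T_e=(1+|e|)^{d+1}$ and $v_e=v_e^{T_e}$. For $|e|>R$ put $v_e=0$. Let
\[
A_e(t)=\max_y\partial_yv_e(t,y),\qquad A=\sum_eA_e .
\]
Apply the Burkholder--Davis--Gundy inequality in $W^{4,2}\subset C^3$ to \eqref{eq:Z} with $T=T_e$. Since the $\sigma_{e,j}$ decay rapidly in $|e|$, every moment of $z=\sup_\tau\|Z(\tau)\|_{C^3}$ decays faster than any power of $|e|$, uniformly in all parameters. Lemma \ref{lem:B}(a) gives $A_e\lesssim T_e^{-1}+z+z^{1/2}$. This proves \eqref{eq:onesided}. As $\sum_e(1+|e|)^{-d-1}<\infty$, we also get
\begin{equation}\label{eq:A}
\|v_e\|_\infty+\|\partial_yv_e\|_1\lesssim A_e,\qquad\sup_t\E A(t)^n\le C_n .
\end{equation}

Let $g=w_e^\delta-v_e$ with $|e|\le R$. Then $\|g\|_\infty\lesssim\Xi^{1/2}+A$ and $\|g\|_2\lesssim Y+A$. Proposition \ref{prop:compare} shows successively that the right sides of
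\begin{gather*}
\av{\|g\|_2}^2\le\av{\|g\|_1}\av{\|g\|_\infty},\qquad\av{\|g\|_2^4}^2\le\av{\|g\|_2}\av{\|g\|_2^7},\\
\av{\|g\|_3^3}^2\le\av{\|g\|_2^4}\av{\|g\|_\infty^2}
\end{gather*}
are $O(\er_3)$. Hence
\begin{equation}\label{eq:L3}
\av{\|w_e^\delta-v_e\|_3^3}\lesssim\er_3\qquad(|e|\le R).
\end{equation}
We also have $\sum_{|e|>R}\|w_e^K\|_2^2+\sum_e\|w_e^K-w_e^\delta\|_2^2\lesssim R^{-2}\Xi$. By \eqref{eq:Xi} and \eqref{eq:choice},
\begin{equation}\label{eq:L2}
\sum_e\av{\|w_e^K-v_e\|_2^2}\lesssim\ep^c .
\end{equation}
Only the directions $e$ and $-e$ share wave vectors, so $\|\cQ\bq^K-\bU\|_2^2\le2\sum_e\|w_e^K-v_e\|_2^2$. Moreover, \eqref{eq:low} gives
\begin{equation}\label{eq:uq}
\av{\|\bu-\bq^K\|_2^2}\lesssim K^{-2}\nu^{-1}+\er_1 .
\end{equation}
This proves \eqref{eq:approx}.

\subsection{Identification of the limit}

Consider a sequence of solutions with $\nu\to0$ and $\ep\le\nu^N$. Then $\ep,\delta,\kappa\to0$ and $R\to\infty$. Fix $e$ and $T$.

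The process \eqref{eq:Z} is centered Gaussian with independent increments. Its laws are tight in $C([0,T];C^3)$, by Kolmogorov's criterion in $W^{5,2}$. For $n,n'\in\mathbb Z\setminus\{0\}$,
\[
\E\,[Z(\tau)]_n\overline{[Z(\tau)]_{n'}}=\sum_j[\sigma_{e,j}^\delta]_n\overline{[\sigma_{e,j}^\delta]_{n'}}\int_0^\tau\ee^{i(n-n')|e|(\tau'-T)/\ep}\,\dd\tau' .
\]
This tends to $\tau\varsigma_{e,|n|}^2$ if $n=n'$ and to zero otherwise. Hence $Z$ converges in law to the process $Z_e$ of \eqref{eq:limit}.

We use the notation of the Appendix. Let $F$ be $1$-Lipschitz on $L^1$ with $|F|\le1$. By Lemma \ref{lem:B}(c), $\E F(\Phi_\kappa^T(Z))\to\E F(\Phi_0^T(Z_e))$. By Lemma \ref{lem:mu}, for every $L\ge1$,
\[
\big|\av{F(v_e^T)}-\E F(\Phi_\kappa^T(Z))\big|\le C/L+2\,\mathbb P(Z\notin O_{T,L}).
\]
The set $O_{T,L}$ is open, and $\av{\|v_e^T-v_e\|_1}\to0$ by Proposition \ref{prop:compare}. The portmanteau theorem gives
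\[
\limsup\big|\av{F(v_e)}-\E F(\Phi_0^T(Z_e))\big|\le C/L+2\,\mathbb P(Z_e\notin O_{T,L}).
\]
Letting $T\to\infty$ and then $L\to\infty$, we obtain $\av{F(v_e)}\to\int F\,\dd\mu_e$ from Lemma \ref{lem:mu}. Theorem \ref{thm:burgers} is proved. \qed

\section{Proof of Theorems \ref{thm:zero} and \ref{thm:inertial}}\label{sec:laws}

We keep the notation of Section \ref{sec:burgers}. By increasing $N$, we may assume that the errors $\ep^c$ are smaller than any prescribed power of $\nu$.

\subsection{The third-order law}

\begin{proposition}\label{prop:third}
For $\nu\le\ell\le1$,
\begin{equation}\label{eq:third}
S_3^\parallel(\ell;\bU)=-\frac{36}{(\gamma+1)d(d+2)}\,\fB_\cQ\,\ell+O\big((\nu\ell)^{1/2}+\ell^3\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $|e|\le R$ and write $w=w_e^\delta$. The functions
\[
\Sigma_2(h)=\av{\|\Delta_hw\|_2^2},\qquad\Sigma_{3,e}(h)=\Av{\int(\Delta_hw)^3}
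\]
are trigonometric polynomials in $h\in\mathbb R$. Integration by parts gives
\[
\frac12\int\Delta_hw\,\partial_y\Delta_h(w^2)=\frac16\,\partial_h\int(\Delta_hw)^3,\qquad\|\Delta_h\partial_yw\|_2^2=2\|\partial_yw\|_2^2-\partial_h^2\|\Delta_hw\|_2^2 .
\]
Apply It\^o's formula to $\frac12\|w\|_2^2$ and to $\frac12\|\Delta_hw\|_2^2$, and average. The error terms of \eqref{eq:profile} are controlled, uniformly in $h$, by Lemmas \ref{lem:nonres} and \ref{lem:scatter} and by \eqref{eq:rem} and \eqref{eq:flux}. We obtain
\begin{align*}
\kappa\av{\|\partial_yw\|_2^2}&=B_e+O(\er_3),\\
\frac\alpha6\Sigma_{3,e}'(h)&=-\kappa\av{\|\Delta_h\partial_yw\|_2^2}+\frac12\sum_j\|\Delta_h\sigma_{e,j}\|_2^2+O(\er_3).
\end{align*}
Combining these and integrating from $0$ to $h$, with $|h|\le1$, gives
\[
\frac\alpha6\Sigma_{3,e}(h)=-2B_eh+\kappa\Sigma_2'(h)+O\Big(|h|^3\sum_j\|\partial_y\sigma_{e,j}\|_2^2\Big)+O(\er_3).
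\]
By \eqref{eq:A} and \eqref{eq:L3}, $\Sigma_2(h)\lesssim\av{A_e^2}|h|+\er_3$. Therefore
\[
\kappa|\Sigma_2'(h)|\le2\kappa\,\Sigma_2(h)^{1/2}\av{\|\partial_yw\|_2^2}^{1/2}\lesssim(\nu|h|)^{1/2}(1+|e|)^{-d-1}+\er_3 .
\]

Put $\bU^\delta=\sum_{|e|\le R}e^\circ w_e^\delta(e^\circ\cdot x)$, and expand $\int(\Delta_{\ell\omega}\bU^\delta\cdot\omega)^3$ in Fourier series. By Lemmas \ref{lem:nonres} and \ref{lem:triad}, the terms that involve two different directions have average $O(\er_1)$. So, uniformly in $\omega$,
\begin{align*}
\Av{\int(\Delta_{\ell\omega}\bU^\delta\cdot\omega)^3}&=\sum_{|e|\le R}(e^\circ\cdot\omega)^3\,\Sigma_{3,e}(\ell\,e^\circ\cdot\omega)+O(\er_1)\\
&=-\frac{12}\alpha\,\ell\sum_{|e|\le R}B_e(e^\circ\cdot\omega)^4+O\big((\nu\ell)^{1/2}+\ell^3+\er_3\big).
\end{align*}
The mean of $(e^\circ\cdot\omega)^4$ over the sphere is $3/(d(d+2))$, and $\sum_{|e|\le R}B_e=\fB_\cQ/2+O(R^{-1})$. Finally, by \eqref{eq:L3} and \eqref{eq:A}, replacing $\bU^\delta$ by $\bU$ causes an error $O(\er_3)$.
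\end{proof}

\subsection{Structure functions and the spectrum}

\begin{proof}[Proof of Theorem \ref{thm:inertial}]
\emph{Step 1: the fields $\bU$ and $\bU^\flat=\ee^{\nu^4\Delta}\bU$.} Let $\bw$ be either of them, and put $X=\Delta_{\ell\omega}\bw\cdot\omega$. By \eqref{eq:A} and the definition of $A_e$,
\begin{equation}\label{eq:BV}
\|\bw\|_\infty+\|\nabla\bw\|_1\lesssim A,\qquad X\le A\ell,\qquad\int_\T X=0 .
\end{equation}
For $\bU$ the middle inequality follows from $(e^\circ\cdot\omega)\Delta_{\ell e^\circ\cdot\omega}v_e\le A_e\ell(e^\circ\cdot\omega)^2$. All three properties are preserved by the heat semigroup. Hence, for all $\ell>0$,
\begin{equation}\label{eq:Supper}
S_p(\ell;\bw)\lesssim\ell\quad(p\ge1),\qquad S_p(\ell;\bw)\le S_1(\ell;\bw)^p\lesssim\ell^p\quad(p<1).
\end{equation}
By \eqref{eq:BV} we also have $\|\bU-\bU^\flat\|_3^3\lesssim A^3\nu^2$. So, for $\nu\le\ell\le1$,
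\[
|S_3^\parallel(\ell;\bU)-S_3^\parallel(\ell;\bU^\flat)|\lesssim\ell^{2/3}\nu^{2/3}\le(\nu\ell)^{1/2}.
\]
Thus \eqref{eq:third} holds for both fields.

From now on let $C\nu\le\ell\le1/C$ with $C$ large. Since $\fB_\cQ>0$, \eqref{eq:third} gives $S_3\ge|S_3^\parallel|\gtrsim\ell$. For $1\le p<3$, bound $S_3$ by interpolation between $S_p$ and $S_4$. For $p>3$, bound it by interpolation between $S_1$ and $S_p$. Together with \eqref{eq:Supper}, this yields $S_p\gtrsim\ell$ for all $p\ge1$.

Let $p<1$, and write $\mathbf E$ for the combined average over $t$, the probability space, $\omega$ and $x$. By \eqref{eq:BV}, the positive part $X_+$ satisfies $\mathbf EX_+=S_1/2\gtrsim\ell$ and $\mathbf EX_+^2\lesssim\ell^2$. H\"older's inequality gives
\[
(\mathbf EX_+)^{2-p}\le\mathbf EX_+^p\,(\mathbf EX_+^2)^{1-p},
\]
and hence $S_p\gtrsim\ell^p$.

\emph{Step 2: the solution.} The operator $\ee^{\nu^4\Delta}\cQ$ maps $L^1$ into $L^\infty$ with norm $O(\nu^{-2d})$. So $\Delta^\flat=\|\bu^\flat-\bU^\flat\|_\infty$ satisfies
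\[
\Delta^\flat\lesssim\nu^{-2d}\big(\|(\vr-1)\bu\|_1+\|\cQ\bu-\bU\|_2\big),\qquad\Delta^\flat\lesssim\nu^{-2d}(Y+A).
\]
Fix an integer $n\ge\max(p,3)$. By \eqref{eq:approx} and \eqref{eq:moments},
\[
\av{(\Delta^\flat)^n}\le\av{\Delta^\flat}^{1/2}\av{(\Delta^\flat)^{2n-1}}^{1/2}\lesssim\nu^{-C_n}\ep^c\le\nu^{2n}
\]
if $N$ is large. Similarly, $\av{\|\cQ\bu-\bU\|_2^2}\lesssim\nu^4$. These errors are small compared with $\ell\ge\nu$. So (a) and (b) follow from Step 1, using Minkowski's inequality for $p\ge1$ and the subadditivity of $|\cdot|^p$ for $p<1$. We also obtain $S_2(\ell';\cQ\bu)\lesssim\ell'$ for every $\ell'\ge\nu^2$.

\emph{Step 3: the spectrum.} Put $E_k=|\widehat{(\cQ\bu)}_k|^2$. Since $\widehat{(\cQ\bu)}_k$ is parallel to $k$,
\[
S_2(\ell';\cQ\bu)=\Av{\sum_kE_k\,\phi(\ell'|k|)},\qquad\phi(z)=2\int_{\mathbb S^{d-1}}\omega_1^2(1-\cos z\omega_1)\,\dd\omega\asymp\min(z^2,1).
\]
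The upper bound on $S_2$ therefore gives, for $0<\lambda\le\nu^{-2}$,
\[
\Av{\sum_{|k|\ge\lambda}E_k}\lesssim\frac1\lambda,\qquad\Av{\sum_{|k|\le\lambda}|k|^2E_k}\lesssim\lambda .
\]
The first estimate is the upper bound in (c). Using both with $\lambda=\Lambda/\ell$ and $\lambda=1/(\Lambda\ell)$ respectively, we get
\[
\ell\lesssim S_2(\ell;\cQ\bu)\lesssim\frac\ell\Lambda+\Av{\sum_{1/(\Lambda\ell)\le|k|\le\Lambda/\ell}E_k}.
\]
A large fixed $\Lambda$ gives the lower bound.

Under (P), Proposition \ref{prop:diss} shows that \eqref{eq:approx} holds with $\bu$ in place of $\cQ\bu$. Step 2 then applies without $\cQ$, and the sum in (c) changes by $O(\ep^c)$.
\end{proof}

\subsection{The zeroth law}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
The statements on the dissipation and on $\nabla\cP\bu$ are contained in Proposition \ref{prop:diss}.

The function $F_L(v)=\int\min(v^2,L^2)$ is bounded and Lipschitz on $L^1$, and $0\le\|v_e\|_2^2-F_L(v_e)\lesssim A_e^4/L^2$. Theorem \ref{thm:burgers} and monotone convergence give
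\[
\av{\|v_e\|_2^2}\to\int\|v\|_2^2\,\mu_e(\dd v).
\]
These averages are $O((1+|e|)^{-2d-2})$. Hence $\fE<\infty$ and $\sum_e\av{\|v_e\|_2^2}\to\fE$. By \eqref{eq:L2} and \eqref{eq:equi}, both $\av{\|\cQ\bq^K\|_2^2}$ and $\av{\|\varphi^K\|_2^2}$ tend to $\fE$. Now \eqref{eq:uq} gives $\av{\|\cQ\bu\|_2^2}\to\fE$, and Proposition \ref{prop:closure} gives $\av{\ep^{-2}\int H}\to\fE/2$.

Under (P) we have $\av{\|\cP\bu\|_2^2}\to0$, and $\int(\vr-1)|\bu|^2$ is negligible. So $\av{\int\vr|\bu|^2}\to\fE$ and $\av\cE\to\fE$.

Finally, apply Theorem \ref{thm:inertial}(a) with $p=2$ at the fixed scale $\ell=1/C$. It gives $4\av{\|\cQ\bu\|_2^2}\ge S_2(\ell;\cQ\bu)\gtrsim1$, so $\fE>0$.
\end{proof}

\appendix
\section{The forced Burgers equation}

The results of this appendix are standard, cf.\ \cite{EKMS,BK}. We include proofs because we need uniformity in the period, the viscosity and the noise. On a circle of length $2\pi/|e|$ consider
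\begin{equation}\label{eq:B}
\partial_\tau(v-Z)+\frac\alpha2\partial_y(v^2)=\kappa\partial_y^2v,\qquad0\le\tau\le T .
\end{equation}
Here $0<\kappa\le1+\beta$, $Z\in C([0,T];C^\infty)$, $Z(0)=0$, and $Z(\tau)$ and $v(0)$ are smooth with zero mean. This is a semilinear parabolic equation for $v-Z$. It has a unique solution, smooth in $y$ and depending continuously on the data. We write $\Phi_\kappa^T(Z)$ for $v(T)$ when $v(0)=0$, and put $z=\sup_\tau\|Z(\tau)\|_{C^3}$.

\begin{lemma}\label{lem:B}
The following statements hold, with constants in {\rm(a)} independent of $e$, $\kappa$, $T$ and $v(0)$.
\begin{enumerate}
\item $\|v(\tau)\|_\infty+\|\partial_yv(\tau)\|_1\lesssim\max_y\partial_yv(\tau)\lesssim\tau^{-1}+z+z^{1/2}$. If $v(0)=0$, the term $\tau^{-1}$ can be omitted.
\item If $v'$ solves \eqref{eq:B} with the same $Z$ and an additional source $h$, then
\[
\|v(T)-v'(T)\|_1\le\|v(0)-v'(0)\|_1+\int_0^T\|h\|_1\,\dd\tau .
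\]
\item If $Z$ and $Z'$ lie in a bounded set of $C([0,T];C^3)$, then, with a constant depending on this set,
\[
\|\Phi_\kappa^T(Z)-\Phi_{\kappa'}^T(Z')\|_1^2\lesssim\sup_\tau\|Z-Z'\|_\infty+\kappa+\kappa' .
\]
Hence $\Phi_\kappa^T$ extends continuously to $C^3$-valued paths. As $\kappa\to0$, it converges uniformly on bounded sets to a continuous map $\Phi_0^T$ with values in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first inequality holds because $v$ and $\partial_yv$ have zero mean and the period is bounded. The function $q=\partial_y(v-Z)$ solves
\[
\partial_\tau q+\alpha v\,\partial_yq-\kappa\partial_y^2q=-\alpha(q+\partial_yZ)^2-\alpha v\,\partial_y^2Z+\kappa\partial_y^3Z .
\]
Put $\bar q=\max_yq\ge0$, so that $\|v\|_\infty\lesssim\bar q+z$. Evaluating at a maximum point, we get $\bar q\,'\le-\alpha\bar q^2/2$ for almost every $\tau$ at which $\bar q\ge C(z+z^{1/2})$. The claim follows by comparison with this ordinary differential equation.

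(b) Multiply the equation for $v-v'$ by a smooth approximation of $\operatorname{sign}(v-v')$ and integrate.

(c) Let $v,v'$ be the two solutions. Define $\chi$ by $\chi(0)=0$ and
\[
\partial_\tau\chi=-\frac\alpha2(v^2-v'^2)+\kappa\partial_yv-\kappa'\partial_yv' .
\]
Then $\partial_y\chi=(v-Z)-(v'-Z')$. With $\bar v=(v+v')/2$ we have
\[
\partial_\tau\chi+\alpha\bar v\,\partial_y\chi=-\alpha\bar v(Z-Z')+\kappa\partial_yv-\kappa'\partial_yv' .
\]
By (a), $\max\partial_y\bar v$, $\|\bar v\|_\infty$, $\|\partial_yv\|_1$ and $\|\partial_yv'\|_1$ are bounded. Gronwall's lemma gives $\|\chi(T)\|_1\lesssim\sup\|Z-Z'\|_\infty+\kappa+\kappa'$. Now use $\|\partial_y\chi\|_1^2\lesssim\|\chi\|_1\|\partial_y^2\chi\|_1$.
\end{proof}

For $L\ge1$, let $O_{T,L}\subset C([0,T];C^3)$ be the open set of paths such that, for some integer $0\le i\le T/L-1$,
\[
\sup_{iL\le\tau\le(i+1)L}\|Z(\tau)-Z(iL)\|_{C^3}<L^{-2}.
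\]

\begin{lemma}\label{lem:mu}
If $Z\in O_{T,L}$, any two solutions of \eqref{eq:B} satisfy $\|v(T)-v'(T)\|_1\le C/L$. For fixed $L$, $\mathbb P(Z_e\in O_{T,L})\to1$ as $T\to\infty$. The laws of $\Phi_0^T(Z_e)$ converge weakly on $L^1$ to a probability measure $\mu_e$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:B}(a) on $[iL,(i+1)L]$, both solutions are $O(1/L)$ at the end of this interval. By (b), their distance does not increase afterwards.

A centered Gaussian measure on a separable Banach space gives positive mass to every ball around the origin. The second claim follows because $Z_e$ has independent stationary increments.

Let $T'>T$. Then $\Phi_\kappa^{T'}(Z_e)$ is the value after time $T$ of a solution driven by the increments of $Z_e$ on $[T'-T,T']$. So the laws of $\Phi_\kappa^{T'}(Z_e)$ and $\Phi_\kappa^T(Z_e)$ are within $C/L+2\,\mathbb P(Z_e\notin O_{T,L})$ of each other in the bounded Lipschitz metric. This bound passes to the limit $\kappa\to0$. Hence the laws of $\Phi_0^T(Z_e)$ form a Cauchy family in a complete metric space.
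\end{proof}

\begin{thebibliography}{99}

\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier--Stokes equations, Comm. Math. Phys. 367 (2019), 1045--1075.

\bibitem{Bor} A. Boritchev, Sharp estimates for turbulence in white-forced generalised Burgers equation, Geom. Funct. Anal. 23 (2013), 1730--1771.

\bibitem{BK} A. Boritchev, S. Kuksin, \emph{One-Dimensional Turbulence and the Stochastic Burgers Equation}, Math. Surveys Monogr. 255, Amer. Math. Soc., 2021.

\bibitem{BFH} D. Breit, E. Feireisl, M. Hofmanov\'a, Incompressible limit for compressible fluids with stochastic forcing, Arch. Ration. Mech. Anal. 222 (2016), 895--926.

\bibitem{book} D. Breit, E. Feireisl, M. Hofmanov\'a, \emph{Stochastically Forced Compressible Fluid Flows}, De Gruyter, 2018.

\bibitem{BFHM} D. Breit, E. Feireisl, M. Hofmanov\'a, B. Maslowski, Stationary solutions to the compressible Navier--Stokes system driven by stochastic forces, Probab. Theory Related Fields 174 (2019), 981--1032; arXiv:1703.03177.

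\bibitem{BDL} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, Comm. Math. Phys. 400 (2023), 1507--1533.

\bibitem{CCY} G.-Q. Chen, M. Coti Zelati, C. C. Yeung, Vanishing Mach number limit of stochastic compressible flows, arXiv:2311.14660.

\bibitem{CG} G.-Q. Chen, J. Glimm, Kolmogorov-type theory of compressible turbulence and inviscid limit of the Navier--Stokes equations in $\mathbb R^3$, Phys. D 400 (2019), 132138.

\bibitem{CP} A. Cheskidov, Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.

\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{Dan} R. Danchin, Zero Mach number limit for compressible flows with periodic boundary conditions, Amer. J. Math. 124 (2002), 1153--1219.

\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, Ann. of Math. 151 (2000), 877--960.

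\bibitem{KP} B. B. Kadomtsev, V. I. Petviashvili, On acoustic turbulence, Soviet Phys. Dokl. 18 (1973), 115--116.

\bibitem{KK} E. A. Kochurin, E. A. Kuznetsov, Three-dimensional acoustic turbulence: weak versus strong, Phys. Rev. Lett. 133 (2024); arXiv:2407.08352.

\bibitem{KM} S. Kuksin, A. Maiocchi, Resonant averaging for weakly nonlinear stochastic Schr\"odinger equations, arXiv:1309.5022.

\bibitem{Lin} E. Lindborg, A note on acoustic turbulence, J. Fluid Mech. 874 (2019), R2.

\bibitem{LM} P.-L. Lions, N. Masmoudi, Incompressible limit for a viscous compressible fluid, J. Math. Pures Appl. 77 (1998), 585--627.

\bibitem{Mas} N. Masmoudi, Incompressible, inviscid limit of the compressible Navier--Stokes system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001), 199--224.

\bibitem{Men} P. R. Mensah, Existence of martingale solutions and the incompressible limit for stochastic compressible flows on the whole space, arXiv:1612.03344.

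\bibitem{Sch} S. Schochet, Fast singular limits of hyperbolic PDEs, J. Differential Equations 114 (1994), 476--512.

\bibitem{ZS} V. E. Zakharov, R. Z. Sagdeev, Spectrum of acoustic turbulence, Soviet Phys. Dokl. 15 (1970), 439--441.

\end{thebibliography}

\end{document}
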